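# The typical landscape of a spherical spin glass: critical points, homology, and a min–max semicircle law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Auffinger and Ben Arous asked how many critical points of each index a random function on a high-dimensional sphere has, and what the topology of its level sets is. They computed expectations. We give answers for a typical sample. For every mixture and every index, the number of critical points has the exponential rate of its mean, and the Betti numbers of sublevel sets attain the same rate. Without a quadratic term, the total count concentrates at its mean. Finally, the min–max values of an even mixture follow a semicircle law whose edge is exactly the algorithmic threshold. That threshold is therefore a topological transition of the sublevel sets.

## 1. Introduction

Let $S$ be the unit sphere of $\mathbb R^N$, let $n=N-1$, and let

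$$f(x)=N^{-1/2}\sum_{p\ge2}\beta_p\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p}.$$

The $J$'s are independent standard Gaussians, $\beta_p\ge0$, $\sum 2^p\beta_p<\infty$, and $\beta_p>0$ for some $p\ge3$. This is the function $H_N(\sqrt Nx)/N$ of [AB]. Its covariance is $\xi(x\cdot x')/N$, where $\xi(q)=\sum\beta_p^2q^p$ is the *mixture*. The mixture is *pure* if it has one term.

Let $\mathrm{Crt}$ be the number of critical points of $f$ on $S$, and $\mathrm{Crt}_k$ the number of index $k$. Write $S_u=\{x\in S:f(x)\le u\}$. Homology has $\mathbb Z_2$ coefficients.

Put $a=\xi'(1)$ and $b=\xi''(1)>a$. For $\gamma\in[0,1]$ define $s(\gamma)\in[-1,1]$ by $\frac2\pi\int_{-1}^{s(\gamma)}\sqrt{1-t^2}\,dt=\gamma$, and set

$$\Sigma(\gamma)=\frac12\log\frac ba-\frac{b-a}{b+a}s(\gamma)^2>0,\qquad u(\gamma)=\frac{2a\sqrt b}{a+b}s(\gamma),\qquad \mathrm{ALG}=\int_0^1\sqrt{\xi''(q)}\,dq .$$

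### Previous results

**Means.** The mean of $\mathrm{Crt}_k$ has exponential rate $\Sigma(k/N)$ [ABC, AB]. The mean Euler characteristic of $S_u$ was computed in [AB].

**Pure models.** Let $\xi=q^p$ and $E_\infty=2\sqrt{(p-1)/p}$. Subag [S1] proved concentration of the count at levels below $-E_\infty$; see [AG] for finite indices there. Subag and Zeitouni [SZ] treated levels above $-E_\infty$ for $p\ge32$ and left $3\le p<32$ open.

**Mixed models.** Moments were matched near the ground state for special mixtures in [BSZ, HS2]. Belius and Schmidt [BS] matched the first two moments at exponential scale, for every mixture, for local extrema with given radial derivative. Such matching bounds the count from below only with probability $e^{-o(N)}$. See the survey [S3].

**Topology.** In pure models the components of $S_u$ are understood for $u<-E_\infty$; see [AMS]. Gayet and Welschinger [GW] estimated Betti numbers of random hypersurfaces in the opposite regime of fixed dimension and large degree.

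**Algorithms.** Subag's algorithm reaches the level $-\mathrm{ALG}$ [S2]. For even mixtures, Huang and Sellke proved that no Lipschitz algorithm goes lower [HS1]. To my knowledge, no topological meaning of this level was known for mixed models.

### New results

**Theorem 1 (every mixture, every index).** Let $0\le k\le n$ with $k/N\to\gamma\in[0,1]$. Then, in probability,

$$\tfrac1N\log \mathrm{Crt}_k\to\Sigma(\gamma),\qquad \tfrac1N\log\mathrm{Crt}\to\tfrac12\log(b/a).$$

If $k<n$, then also $\frac1N\log\max_u\dim H_k(S_u)\to\Sigma(\gamma)$ in probability.

The case $k=0$ determines the typical number of local minima of every model. The last assertion says that the Morse inequality $\dim H_k(S_u)\le \mathrm{Crt}_k$ is exponentially sharp in each degree $k<n$.

**Theorem 2 (no quadratic term).** Suppose $\beta_2=0$.

(a) $\mathrm{Crt}/\mathbb E\,\mathrm{Crt}\to1$ in $L^1$. For $\xi=q^p$ with any $p\ge3$, the same holds for the number of critical points in $S_u$, for every $u>-E_\infty$.

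(b) For $0<\gamma<1$, $\ \frac1N\log\dim H_{\lfloor\gamma N\rfloor}(S_{u(\gamma)})\to\Sigma(\gamma)$ in probability.

(c) $\frac1N\log\dim H_*(\{f=0\})\to\frac12\log(b/a)$ in probability. For $\xi=q^p$ the same holds for the image of $\{f=0\}$ in $\mathbb{RP}^n$.

Part (a) gives the concentration in probability expected in [SZ]. For pure models, (b) covers every level in $(-E_\infty,E_\infty)$. By (c), a Kostlan hypersurface of fixed degree $p\ge3$ in $\mathbb{RP}^n$ typically has total Betti number $(p-1)^{n/2+o(n)}$. This is the square root of the Smith–Thom bound at exponential scale.

If $\xi$ is even, $f$ descends to $\mathbb{RP}^n$. Its Lusternik–Schnirelmann *min–max values* $c_0\le\dots\le c_n$ are

$$c_k=\inf\{u:\ H_k(S_u/\pm)\to H_k(\mathbb{RP}^n)\text{ is nonzero}\}.$$

For a quadratic form these are the eigenvalues.

**Theorem 3 (min–max semicircle law).** For every $\varepsilon>0$ there is $K$ such that, for large $N$, with probability at least $1-e^{-N}$, the following hold for all $K\le k\le N-K$.

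(a) If $\xi$ is even, then $|c_k-s(k/N)\,\mathrm{ALG}|\le\varepsilon$.

(b) For every mixture and every $u$, the map $H_k(S_u)\to H_k(S_{u+\varepsilon})$ is zero.

By (a), the rank of $H_*(S_u/\pm)\to H_*(\mathbb{RP}^n)$ is bounded for $u<-\mathrm{ALG}$ and linear in $N$ for $u>-\mathrm{ALG}$. Lipschitz algorithms stop exactly where the sublevel sets cease to carry essential cycles of large dimension. By (b), the exponentially many classes of Theorem 1 in degrees $K\le k\le N-K$ are all short-lived.

We do not determine the typical count at every prescribed energy of a general mixture. That quantity is predicted to differ from the mean in some regions [KK].

### Method

We weight each critical point by the inverse of its Hessian determinant. This removes the determinants from the second moment, which can then be bounded with the sharp constant. A quadratic term is handled by a version of small subgraph conditioning [RW]. Homology comes from nearly degenerate critical points, in the spirit of the local constructions in [NS, GW]. For Theorem 3 we work on inner spheres, as in [S2], and differentiate a min–max value in a parameter, as in [St].

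## 2. Notation and standard inputs

All statements are compatible with rescaling $f$, so **we assume $a=1$**. Constants $c,C>0$ do not depend on $N$.

For a subspace $V\subset\mathbb R^N$, the parts of $f$ that are homogeneous of degree $0,1,2,\dots$ in the $V$-variable are independent. We call them the *sectors* of $V$. At $x\in S$ put

$$E=f(x),\quad R=x\cdot\nabla f(x),\quad g=\nabla f(x)-Rx,\quad M=\nabla^2f(x)|_{x^\perp}.$$

The spherical gradient is $g$ and the spherical Hessian is $M-R$. Taking $V=x^\perp$ shows that $(E,R)$, $g$ and $M$ are independent. We have $\operatorname{Var}R=(1+b)/N$, $\operatorname{Cov}(E,R)=1/N$ and $g\sim\mathcal N(0,\mathrm{Id}/N)$.

The matrix $M$ is GOE, with $\mathbb EM_{ij}^2=b(1+\delta_{ij})/N$ and eigenvalues $\lambda_1\le\dots\le\lambda_n$. Let $\rho$ be the semicircle law on $[-2\sqrt b,2\sqrt b]$, and put

$$r(\gamma)=2\sqrt b\,s(\gamma),\qquad \Omega(r)=\frac{\log b-1}2+\frac{r^2}{4b},\qquad\Theta(r)=\frac{\log b}2-\frac{(b-1)r^2}{4b(b+1)}.$$

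Then $\Theta(r(\gamma))=\Sigma(\gamma)$, and $\Omega(r)=\int\log|t-r|\,d\rho(t)$ for $|r|\le2\sqrt b$. We use the following facts.

**(F1) Kac–Rice** [AW, Ch. 6]. Almost surely $f$ is Morse. For measurable $\Psi\ge0$, the mean of $\sum_{x:g(x)=0}\Psi(x,f)$ is the integral over $S$ of $\mathbb E[\Psi\,|\det(M-R)|\mid g=0]$ times the density of $g$ at $0$. The analogous formula holds for pairs of points at which the joint law of the gradients is nondegenerate.

**(F2) Derivatives** [BSZ, HS1]. For some constant $L$, the event

$$\mathcal L=\Big\{\sup_{|z|\le1}\|\nabla^jf(z)\|_{\rm op}\le L\text{ for }0\le j\le4\Big\}$$

has probability at least $1-e^{-2N}$. After enlarging $L$, the same holds given $g=0$ and a bounded value of $R$ or of $(E,R)$. Indeed, the conditional mean has bounded derivatives, and Anderson's inequality controls the centered part.

**(F3) Spectrum.** Call $M$ *$\alpha$-rigid* if $|\lambda_j-r(j/N)|<N^{-\alpha}\min(j,N-j)^{-1/3}$ for all $j$. For $\alpha<2/3$ this fails with probability smaller than any power of $1/N$ [EYY]. *Rigid* means $0.6$-rigid. Call $M$ *gapped* if all its eigenvalue gaps exceed $N^{-3}$. This has probability $1-o(1)$ [NTV].

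**(F4) Determinants.** For all real $r$ we have $\mathbb E\det(M-r)^2\le N^Ce^{2N\Omega(r)}$. This follows from Cauchy's estimate on $|z|=1-1/n$ in Kösters' formula [K],

$$\sum_n \mathbb E\det(X_n-\mu)^2\,\frac{z^n}{n!}=\frac{e^{\mu^2z/(1+z)}}{(1-z)^{5/2}(1+z)^{1/2}},$$

where $X_n$ is GOE with off-diagonal variance $1$. On compact subsets of $(-2\sqrt b,2\sqrt b)$ we also have $\mathbb E|\det(M-r)|\ge N^{-C}e^{N\Omega(r)}$; see [ABC, Lemma 3.3] and [SZ, §2.3].

Fix $\gamma\in[0,1]$ and put $r_*=r(\gamma)$. We mark each point in one of two ways:

* by $Y=R$, with target value $y_*=r_*$; or
* only if $\beta_2=0$ and $\xi$ is not pure, by $Y=(E,R)$, with $y_*=(u(\gamma),r_*)$.

We write $r$ for the $R$-coordinate of $y$. Let $\mathsf p(y)=\mathsf p(0)e^{-NI(y)}$ be the density of $(g,Y)$ at $(0,y)$. Since $u(\gamma)=\mathbb E[E\mid R=r_*]$, both marks have $I(y_*)=r_*^2/(2+2b)$. For $Y=R$, Stirling's formula gives

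$$|S|\,\mathsf p(r)\,e^{N\Omega(r)}=N^{O(1)}e^{N\Theta(r)}.\tag{1}$$

By [BG], the probability that $M-r$ has index $k$ is at most $e^{-c_\varepsilon N^2}$ unless $|\rho(-\infty,r]-k/N|\le\varepsilon$. So (F1), (F4), (1) and Cauchy–Schwarz give, when $k/N\to\gamma$,

$$\mathbb E\,\mathrm{Crt}_k\le e^{N\Sigma(\gamma)+o(N)},\qquad \mathbb E\,\mathrm{Crt}\le N^Cb^{N/2}.\tag{2}$$

With Markov's inequality and the Morse inequalities, this proves the upper bounds in Theorems 1 and 2(b).

## 3. The two-point kernel

Let $x_1,x_2\in S$ have overlap $q=x_1\cdot x_2\in(-1,1)$. Let $V=\{x_1,x_2\}^\perp$. Let $e_i$ be the unit tangent at $x_i$ pointing toward the other point, and put $t_i=g_i\cdot e_i$.

The vector $(g_1,Y_1,g_2,Y_2)$ is nondegenerate. Indeed, a form of degree $p\ge3$ can have arbitrary Euclidean gradients at $x_1,x_2$, and two different degrees allow arbitrary values as well. Let $\mathsf p_q(\mathbf y)$ be its density at $g_1=g_2=0$, $(Y_1,Y_2)=\mathbf y$. Write $\mathbb E_{q,\mathbf y}$ for the corresponding conditional expectation. With $\nu_N$ the density of the overlap of two uniform points, define

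$$K_N(q,\mathbf y)=\nu_N(q)\,\frac{\mathsf p_q(\mathbf y)}{\mathsf p(y_1)\mathsf p(y_2)}.$$

Put $\phi=\xi'(q)$, $\psi=\xi''(q)$, and

$$A=1-\phi^2,\qquad B=1-q\phi,\qquad D=1-q^2.$$

Differentiating the covariance gives

$$N\mathbb ER_1R_2=q(\phi+q\psi),\qquad N\mathbb ER_1t_2=\sqrt D(\phi+q\psi),\qquad N\mathbb Et_1t_2=D\psi-q\phi .$$

Hence the variance of $(R_1+R_2)/\sqrt2$ given $t_1,t_2$ is $(1+b+\omega)/N$, where

$$\omega=\frac{(\phi+q\psi)(q-\phi)}{B+D\psi}=\frac{A+B\psi}{B+D\psi}-1.\tag{3}$$

The next lemma is a quantitative form of the inequality behind the moment matching in [BS].

**Lemma 4.** For every mixture and $0<q<1$,

$$h(b,\omega):=\frac{4b\,\omega}{(1+b)(1+b+\omega)}\le\frac{A-D}{A+D}.$$

*Proof.* We have $0<\phi<q$, so $\omega>0$. The function $\xi'$ maps the unit disc into itself, so the Schwarz–Pick lemma gives $\psi\le A/D$. Since $B^2-AD=(q-\phi)^2$, expression (3) increases with $\psi$. Therefore

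$$\omega\le\omega_0:=\frac{(A-D)B}{D(A+B)}.$$

By convexity of $\xi'$,

$$b\ge b_0:=\frac{1-\phi}{1-q}\ge \frac AD\ge1+\omega_0.$$

The function $h$ increases in $\omega$, and decreases in $b$ when $b^2\ge1+\omega$. So $h(b,\omega)\le h(b_0,\omega_0)$. Finally, substitution gives

$$\frac1{h(b_0,\omega_0)}-\frac{A+D}{A-D}=\frac{(q-\phi)(q+\phi-2q\phi)}{4(q+\phi)(1-q\phi)}\ge0.\qquad\square$$

Set

$$\delta=N^{-0.4},\quad \kappa=\xi''(0)<1,\quad\theta=\frac{2\sqrt\kappa\, r_*}{1+b},\quad\Lambda=\frac1{(1-\kappa)\sqrt{(1+\kappa)^2-\theta^2}}.$$

Since $\theta^2\le4\kappa$, the constant $\Lambda$ is finite. It equals $1$ when $\beta_2=0$.

**Lemma 5.** Let $\bar K_N(q)$ be the supremum of $K_N(q,\mathbf y)$ over $|y_i-y_*|\le\varepsilon_N$, where $\varepsilon_N\to0$. There is $q_0>0$ such that, for large $N$,

$$\bar K_N(q)\le C\sqrt N(1-q)^{-C}e^{-cNq^2}\quad(-q_0\le q<1),\qquad\int_{-\delta}^\delta\bar K_N\,dq\le\Lambda+o(1).$$

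*Proof.* The $V$-components of $g_1,g_2$ have correlation $\phi$ and are independent of $(Y_i,t_i)_{i=1,2}$. Let $\Gamma_q/N$ be the covariance of $(Y_1,Y_2)$ given $t_1,t_2$. Then

$$K_N=(1+o(1))\sqrt{\tfrac N{2\pi}}\;\Pi(q)\,e^{N\Delta},\qquad\Delta=-\tfrac12\log\tfrac AD+I(y_1)+I(y_2)-\tfrac12\mathbf y^T\Gamma_q^{-1}\mathbf y .$$

Here $\Pi(q)$ is a constant times $AD^{-3/2}d(q)^{-1/2}$, where $d(q)$ is the determinant of $N\operatorname{Cov}(Y_1,Y_2,t_1,t_2)$. The function $d$ is positive on $(-1,1)$ and analytic at $1$. So $\Pi\le C(1-q)^{-C}$ on $[-\frac12,1)$. At $q=0$ the only correlation between the two points in this vector is that of $t_1$ with $t_2$, so $\Pi(0)=(1-\kappa^2)^{-1/2}$.

*Small $q$.* We have $\Gamma_q=\Gamma_0+O(q^2)$, and the error is $O(|q|^3)$ if $\beta_2=0$. Thus $\Delta$ is $q^2$ times a polynomial in $\mathbf y$, plus $O(|q|^3)$. If $\beta_2=0$ this polynomial is $-\frac12$. Otherwise $Y=R$, and we evaluate it at $y_1=y_2=r_*$ using (3), which gives $\omega=\frac{2\kappa(1-\kappa)}{1+\kappa}q^2+O(|q|^3)$. In both cases

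$$\Delta=-\tfrac12(c_*+o(1))q^2+O(|q|^3),\qquad c_*=\frac{1-\kappa}{1+\kappa}\big((1+\kappa)^2-\theta^2\big)>0 .$$

This proves the pointwise bound on $[-q_0,q_0]$ for small $q_0$. It also proves the integral bound, since $\Pi(0)c_*^{-1/2}=\Lambda$.

*The range $q\ge q_0$.* Let $\bar r=(r_1+r_2)/2$. Cauchy–Schwarz gives $\frac12\mathbf y^T\Gamma_q^{-1}\mathbf y\ge\bar r^2/(1+b+\omega)$. Since $r_*^2\le4b$, Lemma 4 yields

$$\Delta\le\tau-\operatorname{artanh}\tau+o(1),\qquad\tau=\frac{A-D}{A+D}.$$

The function $\tau$ is positive and continuous on $[q_0,1)$ and tends to $(b-1)/(b+1)$ at $1$. So $\Delta\le-c$ on this range. $\square$

## 4. Counting without determinants

A *weight* is a function $w=w_N(y,M)$ that depends on $M$ only through its spectrum. It is *admissible* if the following hold.

* **(W1)** $0\le w\le e^{N^{0.1}}$ and $\int\mathbb E\,w(y,M)\,dy\to1$.
* **(W2)** Wherever $w>0$, we have $|y-y_*|\le\varepsilon_N\to0$, $M$ is rigid, and $\operatorname{dist}(r,\operatorname{spec}M)\ge N^{-C}$.
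* **(W3)** $\int\mathbb E_{q,\mathbf y}[w(y_1,M_1)w(y_2,M_2)]\,d\mathbf y\le1+o(1)$, uniformly in $|q|\le\delta$.
* **(W4)** If $\beta_2>0$, then $\int w(y,M)\,dy\le1$ for every $M$.

Use the chart $F_x(z)=f(\sqrt{1-|z|^2}\,x+z)$ for $z\in x^\perp$. Let $v$ be a unit eigenvector of $M-R$ for the eigenvalue nearest $0$. Call $x$ *good* if $\mathcal L$ holds and $|\partial_v^3F_x(0)|\ge1/N$. Define

$$Z=\sum_{x\text{ good critical}}z_x,\qquad z_x=\frac{w(Y,M)}{|S|\,\mathsf p(Y)\,|\det(M-R)|}.$$

**Proposition 6.** Let $w$ be admissible. With probability $1-o(1)$, at least $e^{N\Sigma(\gamma)-o(N)}$ good critical points have $w>0$. If $\beta_2=0$, then $Z\to1$ in $L^2$.

*Proof.* **Step 1: each term is small.** Suppose $w>0$. There are $O(\sqrt N)$ indices $j$ with $|r(j/N)-r|\le N^{-1/2}$, and each contributes $O(\log N)$ to $\log|\det(M-r)|$. By rigidity the other eigenvalues may be replaced by $r(j/N)$, with total error $o(N)$. So $\log|\det(M-r)|=N\Omega(r_*)+o(N)$, and

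$$z_x\le e^{-N\Sigma(\gamma)+o(N)}.\tag{4}$$

For the first assertion it therefore suffices to show that $Z$ is bounded away from $0$ in probability.

**Step 2: first moment.** Fix $x$ and define the measure

$$\mathbb Q(\,\cdot\,)=\int\mathbb E[w(y,M)\mathbf 1_{\,\cdot}\mid g=0,\,Y=y]\,dy.$$

Its mass tends to $1$, and (F1) gives $\mathbb EZ=\mathbb Q(x\text{ is good})$. By (F2), $\mathbb Q(\mathcal L^c)\to0$. Also

$$\partial_v^3F_x(0)=\nabla^3f(x)[v,v,v]-3\nabla^2f(x)[x,v].$$

Given the sectors of $x^\perp$ of degree at most $2$, the first term is Gaussian with variance $6\xi'''(1)/N$ and the second is fixed. So $|\partial^3_vF_x(0)|<1/N$ has $\mathbb Q$-measure $O(N^{-1/2})$. Hence $\mathbb EZ\to1$.

**Step 3: second moment.** Let $Z_T$ be the sum of $z_xz_{x'}$ over pairs with overlap in $T$. By (F1), for $T\subset(-1,1)$,

$$\mathbb EZ_T\le\int_T\int K_N(q,\mathbf y)\,\mathbb E_{q,\mathbf y}[w(y_1,M_1)w(y_2,M_2)]\,d\mathbf y\,dq .$$

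Lemma 5 and (W3) give $\mathbb EZ_{[-\delta,\delta]}\le\Lambda+o(1)$.

On $\mathcal L$, Taylor's formula and (W2) show that distinct counted points have $q\le1-N^{-C'}$. So the distinct pairs with $q\ge-q_0$ and $|q|>\delta$ contribute at most $N^Ce^{2N^{0.1}-cN^{0.2}}\to0$ in mean. The diagonal contributes $o(1)$ by (4).

For the remaining overlaps, expanding $|\sum z_xx|^2\ge0$ gives

$$q_0Z_{[-1,-q_0]}\le\delta Z_{[-\delta,\delta]}+Z_{(\delta,1]}.$$

Thus $\mathbb EZ^2\le\Lambda+o(1)$. If $\beta_2=0$, then $\Lambda=1$ and the proof is complete.

**Step 4: the quadratic term.** Let $\beta_2>0$. The quadratic part of $f$ is $\frac12\sqrt\kappa\,\langle z,Gz\rangle$, where $G$ is GOE with off-diagonal variance $1/N$. Let $T_j$ be the Chebyshev polynomials, and let $X_j$ be $2\operatorname{tr}T_j(G/2)$, centered and divided by $\sqrt{2j}$. By [J], the $X_j$ converge jointly to independent standard Gaussians.

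Split $G$ along $x$ into a corner $G_{11}$, a column $\mathbf v$, and a minor $\hat G$. These lie in different sectors. Under $\mathbb Q$:

* $G_{11}\to\theta$ in probability;
* $\mathbf v\sim\mathcal N(0,(1-\kappa)\mathrm{Id}/N)$, independently of $\hat G$;
* by (W1) and (W4), the law of $\hat G$ is within $o(1)$ of its original law in total variation.

As formal power series in $z$,

$$\log\det(1-zG+z^2)=-\sum_{j\ge1}\frac{z^j}j\,2\operatorname{tr}T_j(G/2),$$

$$\frac{\det(1-zG+z^2)}{\det(1-z\hat G+z^2)}=1+z^2-zG_{11}-z^2\,\mathbf v^T(1-z\hat G+z^2)^{-1}\mathbf v .$$

The function $t\mapsto(1-zt+z^2)^{-1}$ has integral $1$ against the semicircle law on $[-2,2]$. So the ratio converges coefficientwise in probability. The limit is $1$ under $\mathbb P$. Under $\mathbb Q$ it is

$$1-\theta z+\kappa z^2=(1-\sigma_1z)(1-\sigma_2z),\qquad|\sigma_i|=\sqrt\kappa<1.$$

Therefore, under $\mathbb Q$, the $X_j$ converge to independent Gaussians of variance $1$ and means $m_j=(\sigma_1^j+\sigma_2^j)/\sqrt{2j}$. These means satisfy

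$$e^{\sum m_j^2}=\big[(1-\sigma_1^2)(1-\sigma_2^2)(1-\sigma_1\sigma_2)^2\big]^{-1/2}=\Lambda .$$

Let $(Z_\infty,X^\infty)$ be any subsequential limit in law of $(Z,X)$. For bounded continuous $\Psi$ of finitely many coordinates, (F1) and rotation invariance give $\mathbb E[Z\Psi(X)]=\mathbb Q[\Psi(X)]+o(1)$. Since $Z$ is bounded in $L^2$, it follows that

$$\mathbb E[Z_\infty\mid X^\infty]=\exp\sum_j\big(m_jX_j^\infty-m_j^2/2\big).$$

The right side has second moment $\Lambda$, while $\mathbb EZ_\infty^2\le\Lambda$ by Step 3. So $Z_\infty$ equals the right side, which is positive almost surely. $\square$

## 5. Admissible weights

**Lemma 7.** If $\beta_2=0$, then (W1) and (W2) imply (W3).

*Proof.* **Step 1: one row says little about the spectrum.** Fix a unit vector $e$ and a constant $C_1$. Put $\alpha=(\langle e,Me\rangle,|Me|^2)$, and call the row $Me$ *typical* if $|\alpha-(0,b)|<C_1\delta$. We claim that, uniformly over $y$ and typical rows,

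$$\mathbb E[w(y,M)\mid Me]\le(1+o(1))\,\mathbb E\,w(y,M).\tag{5}$$

Fix a rigid spectrum. Let $v_j=(1,\lambda_j,\lambda_j^2)$ and $U=\sum\zeta_j^2v_j$, where $\zeta$ is a standard Gaussian vector. The direction $\zeta/|\zeta|$ is uniform and independent of $|\zeta|$. So the density of $\alpha$ given the spectrum equals the density of $U$ at $U_0=n(1,\alpha)$, times a constant depending only on $n$.

By rigidity,

$$\mathbb EU=n\mathbf m+O(N^{0.1}),\qquad\operatorname{Cov}U=n\mathbf C+O(N^{0.1}),$$

where $\mathbf m=(1,0,b)$ and $\mathbf C$ is a fixed positive definite matrix. Tilt the law of $U$ by $e^{\vartheta\cdot U}$, with $\vartheta=\mathbf C^{-1}(U_0/n-\mathbf m)=O(\delta)$. Since $N\delta^3\to0$,

$$\log\mathbb Ee^{\vartheta\cdot U}=n\,\vartheta\cdot\mathbf m+\tfrac n2\vartheta^T\mathbf C\vartheta+o(1),$$

and the tilted mean is $U_0+O(N^{0.2})$.

The tilted vector has the law of $\sum\zeta_j^2\tilde v_j$, where $\tilde v_j=v_j/(1-2\vartheta\cdot v_j)$. The $\tilde v_j$ are bounded and $\sum(t\cdot\tilde v_j)^2\ge cn|t|^2$. So its characteristic function has modulus

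$$\prod_j\big(1+4(t\cdot\tilde v_j)^2\big)^{-1/4}\le(1+c|t|^2)^{-cn}.$$

The central limit theorem, Fourier inversion and dominated convergence show that the tilted density at $U_0$ is $(1+o(1))\det(2\pi n\mathbf C)^{-1/2}$.

Undoing the tilt, the density of a typical $\alpha$ is the same for all rigid spectra, up to a factor $1+o(1)$. Rigid spectra have probability $1-o(1)$. By Bayes' formula, for almost every typical row, the conditional law of the spectrum is at most $1+o(1)$ times its unconditional law on the rigid set. This set is open and the conditional law is weakly continuous in the row. So the bound holds for every typical row, which proves (5).

**Step 2: decoupling.** Work under $\mathbb E_{q,\mathbf y}$ with $|q|\le\delta$. The entry $\langle e_i,M_ie_i\rangle$ is Gaussian with variance $O(1/N)$. Its mean is smooth in $q$. The mean vanishes at $q=0$, because there $(Y_1,Y_2)$ is uncorrelated with this entry and with $t_1,t_2$. The $V$-component of $M_ie_i$ has independent centered entries of variance $(b+O(\delta^2))/N$.

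So, for large $C_1$, both rows are typical outside an event of probability $e^{-cN^{0.2}}$. That event is negligible by (W1).

The minors $M_1|_V$ and $M_2|_V$ are independent of the rows and of the conditioning. They are GOE matrices with correlation $\varrho=\xi''(q)/b=O(\delta)$. Given the rows, Nelson's hypercontractive inequality [N] bounds the expectation of $w_1w_2$ by $\|w_1\|_{1+|\varrho|}\|w_2\|_{1+|\varrho|}$. Here $w_i=w(y_i,M_i)$ and the norms are over the minors.

Since $\delta N^{0.1}\to0$, interpolation between $L^1$ and $L^\infty$ gives

$$\|w_i\|_{1+|\varrho|}\le(1+o(1))\max\big(\|w_i\|_1,\,e^{-3N^{0.1}}\big).$$

Apply (5) and integrate over the bounded range of $\mathbf y$. $\square$

Let $\eta=N^{-10}$. For $0\le k<n$ define

$$\mathcal F_k=\{(r,M):\ M\text{ is rigid and gapped, and }\eta\le\lambda_{k+1}-r\le2\eta\}.$$

A good critical point with $(R,M)\in\mathcal F_k$ is a *$k$-fold*. It has index $k$.

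**Lemma 8.** For any mixture, if $k/N\to\gamma$, the weight $w=\eta^{-1}\mathbf 1_{\mathcal F_k}$ with mark $Y=R$ is admissible.

*Proof.* Only (W3) needs an argument. Put $r_0=r((k+1)/N)$ and $d_i=r_i-r_0$. Only $|d_i|\le2N^{-0.6}$ contributes.

Choose $p\ge3$ with $\beta_p>0$. Let $\ell_1,\ell_2$ be the linear forms vanishing on $V$ with $\ell_i(x_j)=\delta_{ij}$. Set

$$\varphi_1=\ell_1^p/p+q\,\ell_1^{p-1}\ell_2,$$

and define $\varphi_2$ symmetrically. Then $\nabla\varphi_i(x_j)=\delta_{ij}x_j$ and $\|\nabla^2\varphi_i(x_j)|_{x_j^\perp}\|=O(|q|)$. The $\varphi_i$ have bounded norm in the Cameron–Martin space of $\sqrt Nf$.

Let $f^0$ have the conditional law for $d=0$. The conditional law for general $d$ is that of $f^0+\sum d_i\bar\varphi_i$, where $\bar\varphi_i$ is the projection of $\varphi_i$ onto the span of the conditioning functionals. The difference $\varphi_i-\bar\varphi_i$ lies in the Cameron–Martin space of $f^0$. So, for $\Psi\ge0$, the Cameron–Martin formula gives

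$$\mathbb E_{q,\mathbf y}\Psi(f)\le\mathbb E\Big[\Psi\big(f^0+\textstyle\sum d_i\varphi_i\big)\,e^{2N^{-0.1}(|W_1|+|W_2|)}\Big].$$

Here the $W_i$ are centered Gaussian functionals of $f^0$ with bounded variance, and they do not depend on $d$.

Fix $f^0$, and let $M_i(d)$ be the matrices of $f^0+\sum d_i\varphi_i$. By Weyl's inequality, the map

$$d\mapsto\big(r_0+d_i-\lambda_{k+1}(M_i(d))\big)_{i=1,2}$$

is the identity plus an $O(\delta)$-Lipschitz map. The preimage of $[-2\eta,-\eta]^2$ therefore has area at most $(1+O(\delta))\eta^2$. Integrating first over $d$ and then over $f^0$ gives (W3). $\square$

## 6. Folds create homology

**Lemma 9.** For large $N$ and every $u$, $\dim H_k(S_u)$ is at least the number of $k$-folds $x$ with $u-\eta^4\le f(x)\le u$.

*Proof.* Fix such a fold and write $F=F_x$. On $\mathcal L$, the derivatives of $F$ up to order $4$ are bounded by a constant on $|z|\le\frac12$.

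The Hessian at $0$ has an eigenvalue $\lambda\in[\eta,2\eta]$ with eigenvector $v$. The other eigenvalues have modulus at least $N^{-4}$. They split the complement of $v$ into a negative space $V_-$ of dimension $k$ and a positive space $V_+$. Choose the sign of $v$ so that $\partial_v^3F(0)=-\mu$, with $1/N\le\mu\le C$.

**Two linked spheres.** Put

$$t_0=3\lambda/\mu\le6N^{-9},\qquad h=\lambda t_0^2/2=\mu t_0^3/6\ge c\eta^3.$$

Write $z=t_0\sigma v+z_-+z_+$ with $z_\pm\in V_\pm$. Take linear coordinates $\zeta_\pm$ on $V_\pm$ in which the quadratic part of $F$ is $\pm h|\zeta_\pm|^2$. Then $|z_\pm|\le2N^{-3}t_0|\zeta_\pm|$. Since $h\ge t_0^3/(6N)$, Taylor's formula gives, on bounded sets,

$$\frac{F(z)-F(0)}h=P+O\big(N^{-2}|(\sigma,\zeta_-,\zeta_+)|^3\big),\qquad P=\sigma^2-\sigma^3-|\zeta_-|^2+|\zeta_+|^2 .$$

Consider the topological spheres

$$\mathcal A_x=\partial\{0\le\sigma\le2,\ |\zeta_-|\le1,\ \zeta_+=0\},\qquad\mathcal B_x=\partial\{-1\le\sigma\le\tfrac12,\ \zeta_-=0,\ |\zeta_+|\le1\},$$

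of dimensions $k$ and $n-1-k$.

On the face $\sigma=0$ of $\mathcal A_x$ we have $P=-|\zeta_-|^2$, and on its other faces $P\le-\frac12$. So $\mathcal A_x\subset S_u$. On $\mathcal B_x$ we have $P\ge\frac18$, and $h/10>\eta^4$. So $\mathcal B_x$ is disjoint from $S_u$.

The sphere $\mathcal B_x$ meets the disc bounded by $\mathcal A_x$ once, transversally, at $(\frac12,0,0)$. So the two spheres have linking number $1$ mod $2$. Both lie within distance $CN^{-9}$ of $x$.

**Folds are separated.** Suppose $z=tv+z'\ne0$, with $z'\perp v$, is a critical point of $F$ with $|z|\le N^{-7}$. The component of $\nabla F(z)=0$ orthogonal to $v$ gives $|z'|\le CN^4t^2$. The $v$-component gives

$$\lambda t-\mu t^2/2+O(N^4|t|^3)=0.$$

Hence $\mu t=(2+o(1))\lambda$ and $|t|\le CN^{-9}$.

The Hessian at $z$ then has $vv$-entry $-(1+o(1))\lambda$. It is at most $-N^{-4}/2$ on $V_-$, and its cross terms are $O(N^{-9})$. Since $N^{-18}\ll\lambda N^{-4}$, it is negative definite on $\mathbb Rv\oplus V_-$. So $z$ has index greater than $k$.

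Distinct $k$-folds are therefore at distance at least $N^{-7}/2$, and their pairs of spheres lie in disjoint balls. The linking matrix of the $\mathcal A_x$ with the $\mathcal B_{x'}$ is the identity. A cycle that bounds in $S_u$ has linking number $0$ with every $\mathcal B_{x'}$. So the $\mathcal A_x$ are independent in $H_k(S_u)$. $\square$

## 7. Proofs of Theorems 1 and 2

**Theorem 1.** Let $k<n$. By Lemma 8 and Proposition 6, with probability $1-o(1)$ there are at least $e^{N\Sigma(\gamma)-o(N)}$ $k$-folds. Their values lie in $[-L,L]$, so some interval of length $\eta^4$ contains a fraction $c\eta^4$ of them. Lemma 9 gives the lower bound on homology.

The case $k=n$ follows from the symmetry $f\mapsto-f$, and the total count follows from $\gamma=\frac12$. The upper bounds follow from (2). $\square$

**Theorem 2(a).** In a pure model $R=pE$. So in both assertions we are counting the critical points with $R\le r_1$, for some $r_1\in(-2\sqrt b,\infty]$. Call this number $\mathcal N$. Take $Y=R$, $r_*=\min(r_1,0)$, and

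$$w_0(r,M)=\mathbf 1_{r\le r_1}\,|S|\,\mathsf p(r)\,|\det(M-r)|\,/\,\mathbb E\mathcal N .$$

By (F1), $\int\mathbb Ew_0\,dr=1$. By (F4) and (1), $\mathbb E\mathcal N\ge N^{-C}e^{N\Theta(r_*)}$, and so

$$\mathbb E\,w_0(r,M)^2\le N^Ce^{-cN(r-r_*)^2}.$$

Let $w$ be $w_0$ restricted to the set where $|r-r_*|\le N^{-1/4}$, $M$ is rigid, $w_0\le e^{N^{0.1}}$, and $\operatorname{dist}(r,\operatorname{spec}M)\ge N^{-C'}$. For each $M$, the last condition removes a set of $r$ of length at most $2N^{1-C'}$. For large $C'$, the displayed bound, (F3) and Cauchy–Schwarz show that the four restrictions lose mass $o(1)$.

So $w$ is admissible by Lemma 7, and $Z\to1$ in $L^2$. Also $Z\le\mathcal N/\mathbb E\mathcal N$, and the right side has mean $1$. Hence $\mathcal N/\mathbb E\mathcal N\to1$ in $L^1$. $\square$

**Theorem 2(b).** Let $k=\lfloor\gamma N\rfloor$. We first show that

$$\mathbb P\big((r,M)\in\mathcal F_k\big)\ge e^{-CN^{0.04}}\qquad\text{for }|r-r_*|\le\eta^4.\tag{6}$$

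Write $M=M^0+T\,\mathrm{Id}$, where $M^0$ is traceless and $T\sim\mathcal N(0,2b/(nN))$ is independent of it. With probability $1-o(1)$, $M^0$ is gapped and $0.65$-rigid. In that case $|\lambda_{k+1}(M^0)-r|\le N^{-0.98}$. Then $(r,M)\in\mathcal F_k$ for all $T$ in an interval of length $\eta$ inside $[-2N^{-0.98},2N^{-0.98}]$. This proves (6).

Take $Y=R$ if $\xi$ is pure and $Y=(E,R)$ otherwise. Let $\mathcal R$ be the interval or square of side $\eta^4$ with upper corner $y_*$, and set

$$w(y,M)=\frac{\mathbf 1_{\mathcal R}(y)\,\mathbf 1_{\mathcal F_k}(r,M)}{|\mathcal R|\;\mathbb P((r,M)\in\mathcal F_k)}.$$

This weight is admissible by (6) and Lemma 7. Every good critical point with $w>0$ is a $k$-fold with value in $[u(\gamma)-\eta^4,u(\gamma)]$. Proposition 6 and Lemma 9 give the lower bound, and (2) gives the upper bound. $\square$

**Theorem 2(c).** Almost surely $0$ is a regular value. Let $\mathcal Z=\{f=0\}$. The Mayer–Vietoris sequence and the Morse inequalities give

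$$\dim H_{\lfloor N/2\rfloor}(S_0)\le\dim H_*(\mathcal Z)\le\mathrm{Crt}+2 .$$

Apply (b) with $\gamma=\frac12$, and (2). In the pure case, the Gysin sequence of the double cover gives

$$\tfrac12\dim H_*(\mathcal Z)\le\dim H_*(\mathcal Z/\pm)\le N\dim H_*(\mathcal Z).\qquad\square$$

## 8. Proof of Theorem 3

For $0<|z|\le1$ let $M_z=\nabla^2f(z)|_{z^\perp}$. It has the law of $\sqrt{\xi''(|z|^2)/b}\;M$. The next lemma is a variant of the uniform spectral estimate in [S2].

**Lemma 10.** For every $\varepsilon>0$ there is $K$ such that, for large $N$, with probability at least $1-e^{-N}$, the event $\mathcal L$ holds and

$$\big|\lambda_j(M_z)-2\sqrt{\xi''(|z|^2)}\,s(j/N)\big|\le\varepsilon$$

for all $0<|z|\le1$ and all $K\le j\le N-K+2$.

*Proof.* By the Hoffman–Wielandt inequality, the average of $K'$ consecutive eigenvalues is $K'^{-1/2}$-Lipschitz in Hilbert–Schmidt norm. For fixed $z$, it therefore deviates from its mean by $\varepsilon/4$ with probability at most $2e^{-cK'N\varepsilon^2}$. By (F3), the mean for the block starting at $j$ is $2\sqrt{\xi''(|z|^2)}\,s(j/N)+o(1)$, uniformly in $j$ and $z$.

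Take an $\varepsilon'$-net of the punctured ball of size at most $(3/\varepsilon')^N$. For large $K'$, a union bound controls all blocks at all net points, outside an event of probability $e^{-2N}$. An eigenvalue with $K'\le j\le N-K'$ lies between the averages of the blocks ending and starting at $j$. So it is controlled too.

On $\mathcal L$, the eigenvalues of $\nabla^2f(z)$ are $L$-Lipschitz in $z$, and they interlace those of $M_z$. If $\varepsilon'$ was chosen small enough, the estimate extends to all $z$ with $K=K'+4$. $\square$

Work on this event. For $0\le t\le1$ and $x\in S$ put $f_t(x)=f(tx)$. Then $f_0=0$, $f_1=f$, and $\|f_t-f_{t'}\|_\infty\le L|t-t'|$. For each $t>0$, $f_t$ is a mixed model. By Fubini's theorem, almost surely $f_t$ is Morse for almost every $t$.

**The index determines the speed of a critical value.** Let $f_t$ be Morse. For $t'$ near $t$, the critical points of $f_{t'}$ form finitely many smooth branches, each of constant index. Along the branch through $x$, the critical value has derivative $\dot c=x\cdot\nabla f(tx)$ at $t$.

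The spherical Hessian of $f_t$ at $x$ is $t^2M_{tx}-t\dot c$. If $x$ has index $k$, then

$$t\,\lambda_k(M_{tx})<\dot c<t\,\lambda_{k+1}(M_{tx}).$$

By Lemma 10, for $K\le k\le N-K+1$ and large $N$,

$$\big|\dot c-2t\sqrt{\xi''(t^2)}\,s(k/N)\big|\le2\varepsilon.\tag{7}$$

So all critical values of a given index move at nearly the same speed.

**Part (a).** Let $c_k(t)$ be the $k$-th min–max value of $f_t$. It is $L$-Lipschitz in $t$, and $c_k(0)=0$.

When $f_t$ is Morse, $c_k(t)$ is the value of a critical point of index $k$. Indeed, across a level with no such point, the map on $H_k$ between sublevel sets is onto. So the image in $H_k(\mathbb{RP}^n)$ does not change there.

Take $t$ at which $f_t$ is Morse and $c_k$ is differentiable. There are finitely many branches, so $c_k(t')$ is the value of one fixed branch of index $k$ along some sequence $t'\to t$. By continuity the same is true at $t$. Hence $c_k'(t)$ satisfies (7). This holds for almost every $t$, and

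$$\int_0^12t\sqrt{\xi''(t^2)}\,dt=\mathrm{ALG}.$$

Integrating gives $|c_k-s(k/N)\,\mathrm{ALG}|\le2\varepsilon$.

**Part (b).** Let $\ell_k(t)$ be the infimum of all $\ell\ge0$ such that $H_k(\{f_t\le u\})\to H_k(\{f_t\le u+\ell\})$ is zero for every $u$. It is finite because $H_k(S)=0$. Inclusions of sublevel sets show that it is $2L$-Lipschitz, and $\ell_k(0)=0$.

When $f_t$ is Morse, $\ell_k(t)$ is the length of the longest interval in the degree-$k$ persistence barcode. So it is either $0$, or a critical value of index $k+1$ minus a critical value of index $k$.

Take $t\in(0,1)$ at which $f_t$ is Morse and $\ell_k$ is differentiable. If $\ell_k(t)=0$, then $\ell_k'(t)=0$. Otherwise the branch argument and (7) give $\ell_k'(t)\le5\varepsilon$ for large $N$. Hence $\ell_k(1)\le5\varepsilon$.

Replacing $\varepsilon$ by $\varepsilon/6$ completes the proof. $\square$
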